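\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Pr{\mathbf P}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}
\def\ob{\mathcal O}\def\En{\mathcal E}\def\rad{\varrho_n}
\def\1{\mathbf 1}\def\bu{\bar u}\def\nn{\mathbf n}\def\dd{\mathsf d}
\def\dist{\operatorname{dist}}\def\cost{\operatorname{cost}}\def\Id{\mathrm{Id}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Boundary fluctuations of the optimal clearing\\ among Bernoulli obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A simple random walk on $\Z^d$, $d\ge2$, is killed by Bernoulli obstacles and conditioned to survive $n$ steps. In a typical supercritical environment it localizes in a ball of radius $\rad\asymp(\log n)^{1/d}$. Ding, Fukushima, Sun and Xu showed that this ball has no obstacles outside a boundary layer of width $\rad^{1-\kappa}$, for some $\kappa>0$. We prove that the width lies between $c\sqrt{\log\rad}$ and $(\log\rad)^C$, so the surface fluctuation exponent is zero. We also obtain a rate in the local limit theorem for the conditioned walk, and show that under the annealed law the range is a ball up to polylogarithmic errors. The main tool is a modification that shifts all obstacles in a box by one lattice step.
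\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Model and main results}
Let $d\ge2$. Independently, each site of $\Z^d$ is open with probability $p\in(0,1)$ and otherwise carries an obstacle. We write $\ob$ for the set of obstacles and $\P$ for its law. A simple random walk $(S_t)$ with law $\Pr^x$, where $\Pr=\Pr^0$, is killed at $\tau=\min\{t\ge0:S_t\in\ob\}$. For $p$ above the site percolation threshold $p_c$, let $\widehat\P$ be $\P$ conditioned on the origin lying in the infinite open cluster. Let $\omega_d$ be the volume of the unit ball and $j^2$ its first Dirichlet eigenvalue. Put
\[
\nu=\log(1/p),\qquad \rad=\big\lfloor(d\log n/(\nu\omega_d))^{1/d}\big\rfloor .
\]
Our starting point is the following result, which builds on \cite{DX17,DX18}.

\begin{thmx}[\cite{DFSX19}]\label{A}
Let $p>p_c$. There are $\kappa,C>0$ and sites $x_n=x_n(\ob)$ with $|x_n|=o(n)$ such that, with $\widehat\P$-probability tending to one, the ball $\mathcal B_n=B(x_n,\rad-\rad^{1-\kappa})$ is open and $\min_{C|x_n|\le t\le n}\Pr(S_t\in\mathcal B_n\mid\tau>n)\to1$.
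\end{thmx}

The exponent $\kappa$ there is small and unspecified. Ding and Xu \cite[Section 1.4]{DX18} ask for the size of the surface fluctuations of the localization ball, and note that no prediction of the exponent was available even for $d=2$. Our first result determines this exponent.

\begin{thm}\label{main}
Let $p>p_c$. There are $C,c>0$ depending on $(d,p)$ and points $z_n=z_n(\ob)\in\R^d$ such that, with $w_n=(\log\rad)^C$ and with $\widehat\P$-probability tending to one, $|z_n-x_n|=o(\rad)$ and:
\begin{enumerate}
\item[(i)] $B(z_n,\rad-w_n)$ is open;
\item[(ii)] every site of $B(z_n,2\rad)\setminus B(z_n,\rad+w_n)$ is within distance $w_n$ of an obstacle;
\item[(iii)] no ball of radius $\rad-c\sqrt{\log\rad}$ centered in $B(z_n,\rad)$ is open.
\end{enumerate}
\end{thm}

\begin{remark}
With the center $z_n$, the ball clearing in Theorem \ref{A} thus holds for every $\kappa<1$. It fails for $\kappa=1$, however the center is chosen. We do not determine the exact power of $\log\rad$, and we have not optimized $C$.
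\end{remark}

The second result adds a rate to the local limit theorem of \cite{DFSX19}, on a slightly shorter time window. Let $\phi_1,\phi_2$ be the positive first Dirichlet eigenfunctions of the unit ball, normalized in $L^1$ and $L^2$ and extended by zero.

\begin{thm}\label{llt}
Let $p>p_c$ and let $C$ be large. With $\widehat\P$-probability tending to one,
\begin{align*}
\sup_{x:\,|x|_1+n\text{ even}}\big|\rad^d\Pr(S_n=x\mid\tau>n)-2\phi_1(\tfrac{x-z_n}{\rad})\big|&\le w_n/\rad,\\
\sup_{x:\,|x|_1+t\text{ even}}\big|\rad^d\Pr(S_t=x\mid\tau>n)-2\phi_2^2(\tfrac{x-z_n}{\rad})\big|&\le w_n/\rad,
\end{align*}
the latter for all $t\in[C|x_n|+(\log n)^C,\,n-(\log n)^C]$.
\end{thm}

Under the annealed law the fluctuation question concerns the range $S_{[0,n]}$; it is raised in \cite{DFSX18,DX18}. Let $R_n\asymp n^{1/(d+2)}$ minimize $H_n(r)=\nu\omega_dr^d+nj^2/(2dr^2)$.

\begin{thm}\label{ann}
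For every $p\in(0,1)$ we have $-\log\P\otimes\Pr(\tau>n)=H_n(R_n)+O(R_n^{d-1})$. Under $\P\otimes\Pr(\,\cdot\mid\tau>n)$, with probability tending to one there is $z$ such that
\[
B(z,R_n-(\log n)^C)\subset S_{[0,n]}\subset B(z,R_n+(\log n)^C).
\]
\end{thm}

Here is the idea. Displacing a patch of the boundary of diameter $s$ by a distance $h$ should cost about $h^2s^{d-2}$ in free energy. A comparison with a perfect ball ignores the microscopic roughness of the boundary, and so has an error of order $s^{d-1}$. Such comparisons cannot give more than $h\le\rad^{1/2}$. We instead shift all obstacles in a box by one lattice step. The rough boundary is carried along intact. An error arises only where the walls of the box meet the boundary, and it has order $s^{d-2}$ up to logarithms. This yields an accurate first variation identity, which we then linearize around the ball.

\subsection{Related works}
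The leading order of the annealed survival probability is due to Donsker and Varadhan \cite{DV79}. Confinement in a ball was proved in \cite{Bol94,Szn91,Pov99}, and covering of the ball for $d\ge3$ in \cite{BC18,DFSX18}. The error in the radius in \cite{DFSX18} is $R_n^{\epsilon}$ for some $\epsilon<1$. For the quenched theory before \cite{DX17,DX18,DFSX19}, see Sznitman's monograph \cite{Szn98}.

Modifying obstacles and following the effect on the tail of the eigenvalue is the strategy of \cite{DFSX19}. The use of the quantitative Faber--Krahn inequality \cite{BDV15} to get a first approximation by a ball follows \cite{DX18}. We regard the principal eigenfunction as an almost minimizer of the Alt--Caffarelli functional \cite{AC81}; compare \cite{DT15,DSS20}. The Lipschitz and nondegeneracy estimates of Section \ref{s:mod} are lattice versions of those in \cite{AC81}. Combining barriers with a linearized boundary problem, as in Section \ref{s:clear}, is modeled on De Silva \cite{DS11}. Feldman \cite{Fel22} uses free boundary regularity for a related deterministic problem, eigenvalue optimization in periodic media. To our knowledge the shift estimate of Section \ref{s:shift} is new.

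\subsection{Organization of the paper and notation}
Section \ref{s:pre} fixes a finite-volume model. Section \ref{s:out} states two propositions about it and deduces the theorems. Sections \ref{s:surf}--\ref{s:clear} prove the propositions.

We use a large parameter $R$. Statements about $v\asymp R^d$ are uniform for $v/R^d$ in any fixed compact subset of $(0,\infty)$. Constants $C,c>0$ may depend on that set, on $(d,p)$, and on the exponents $a,\alpha$ below. The letter $K$ denotes a quantity $(\log R)^C$ that may change from line to line, and $f\lesssim g$ means $f\le Kg$. We write $\nabla,\Delta$ for the forward gradient and Laplacian on the lattice, $D$ for continuum derivatives, and $\|\cdot\|$ for the $\ell^2$ norm. We put $\En(f,g)=\sum_x\nabla f\cdot\nabla g$ and $\En(f)=\En(f,f)$, and $\En_Q$ is the sum over edges inside $Q$. For a set of sites $A$, let $\lambda(A)=\min\En(f)/\|f\|^2$ over $f$ supported in $A$.

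\section{Preliminaries}\label{s:pre}
We use the following facts about the localization island. They are Theorem B, Lemma 2.1 and Theorem 1.1 of \cite{DFSX19}, in our normalization of eigenvalues. The exponent $C_1$ is a large constant fixed in \cite{DX18}.

\begin{thmx}\label{B}
Let $p>p_c$. There are $C_1\ge1$ and a deterministic $\lambda_*\le C\rad^{-2}$ such that
\begin{equation}\label{star}
n^{-d}\le\P\big(\lambda(B(0,(\log n)^{C_1})\setminus\ob)\le\lambda_*\big)\le n^{-d}(\log n)^C.
\end{equation}
With $\widehat\P$-probability tending to one there are $y_*\in B(0,n)$ and a connected set $\mathcal U$ with $\mathcal B_n\subset\mathcal U\subset B(y_*,(\log n)^{C_1})\setminus\ob$ and $\lambda(\mathcal U)\le\lambda_*$, such that for $t_0=\lceil C|x_n|\rceil$,
\[
\Pr(S_{[t_0,n]}\subset\mathcal U\mid\tau>n)\ge1-e^{-\rad^c}.
\]
\end{thmx}

\noindent\textbf{(a) The model on a torus.} Let $\T=(\Z/N\Z)^d$, where $N$ is a power of $2$ with $R^{d+2}\le N\le R^a$ for a fixed $a$. Let $A\subset\T$ be the random set of open sites, for any $p\in(0,1)$, and $\ob=\T\setminus A$. Define
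\[
\lambda=\lambda(A),\quad r=r(A)=j\lambda^{-1/2},\quad v=v(A)=\omega_dr^d,\quad I(v_0)=-\log\P(v(A)\ge v_0).
\]
The function $I$ is nondecreasing, and $\P(I(v(A))>t)\le e^{-t}$ for all $t$.

Let $L=-\Delta-\lambda$, and let $\mathcal L$ be the same operator on $\R^d$. Let $\phi$ be the smooth radial solution of $\mathcal L\phi=0$, which vanishes at radius $r$, normalized by $\phi'(r)=-1$. Put $\phi_+=\phi\1_{B(0,r)}$. Pohozaev's identity gives $\beta:=\int\phi_+^2=dv/(2\lambda)$. Fix a principal eigenfunction $u\ge0$ of $A$ with $\|u\|^2=\beta$, and put
\[
u^{[t]}=(u-t)_+,\quad\bu=u^{[1]},\quad\Omega=\{u>1\},\quad m=-Lu,\quad J(f)=\langle f,Lf\rangle .
\]
Thus $m=0$ on $A$, and $m(x)=\sum_{y\sim x}u(y)$ on $\ob$. Expanding gives
\begin{equation}\label{ims}
J(u+f)=J(f)-2\langle m,f\rangle,\qquad
J(\xi f)=\langle\xi^2f,Lf\rangle+\sum_{\{x,y\}:x\sim y}f(x)f(y)(\xi(x)-\xi(y))^2.
\end{equation}
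Since $v$ is a convex function of $\lambda$ with derivative $-\beta$, any $f\ne0$ supported in a set $A'$ satisfies
\begin{equation}\label{test}
v(A')\ge v-\beta J(f)/\|f\|^2.
\end{equation}
Suppose $r\asymp R$ and $\|u\|_1\le CR^{d+1}$. Testing the eigenvalue equation with $u\wedge t$ and $u^{[t]}$ gives
\begin{equation}\label{trunc}
\En(u\wedge t)\le CtR^{d-1},\quad \|u^{[t]}\|^2\ge\beta(1-Ct/R),\quad \En(u^{[t]})\le\lambda(1+Ct/R)\|u^{[t]}\|^2,
\end{equation}
the last for $t\le cR$.

\medskip\noindent\textbf{(b) Standard estimates.} If $Lf=0$ and $2\cosh\theta=2+\lambda$, then $f(x)\cosh(\theta y)$ is harmonic on $\Z^{d+1}$. So the Harnack inequality and the difference estimates \cite[Section 6.3]{LL10} apply to $f$ in balls of radius at most $CR$. The effective resistance bound in a cube $Q$ of side $\ell$ reads
\begin{equation}\label{res}
|f(x)-f(y)|^2\le C\log(2\ell)\,\En_Q(f),\qquad x,y\in Q.
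\end{equation}
The multilinear interpolation $\hat f$ satisfies $\int|D\hat f|^2\le\En(f)$ and $0\le\|f\|^2-\int\hat f^2\le C\En(f)$. Averaging $\phi_+$ over unit cells shows that a lattice ball of radius $r+C$ has eigenvalue less than $j^2/r^2$. Finally, by \cite{BDV15}, for an open $O\subset\R^d$ and a ball $B$ of the same volume, the first Dirichlet eigenvalues satisfy
\begin{equation}\label{fk}
\lambda_1(O)\ge\lambda_1(B)\Big(1+c\inf_y|O\triangle(B+y)|^2/|B|^2\Big).
\end{equation}

\section{Proof Outline}\label{s:out}
The first proposition describes the tail of the eigenvalue and its increments. The second describes the configurations that realize the tail.

\begin{prop}\label{tail}
For $v,v+h\asymp R^d$,
\begin{gather}
I(v)=\nu v+O(R^{d-1}),\label{surface}\\
|I(v+h)-I(v)-\nu h|\lesssim1+|h|^{\frac{d-2}{d-1}}+|h|/R.\label{fine}
\end{gather}
\end{prop}

\begin{prop}\label{shape}
Fix $\alpha\ge2$ and let $v_0=\omega_dr_0^d\asymp R^d$. Given $v(A)\ge v_0$, the following holds with probability at least $1-\exp(-\frac14(\log R)^\alpha)$. We have $r\le r_0+C$, and there is $z$ such that:
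\begin{enumerate}
\item[(i)] $\|u-\phi_+(\cdot-z)\|_\infty\le K$, and $B(z,r-K)$ is open;
\item[(ii)] if $|x-z|\ge r+K$, then $u(x)\le e^{-(|x-z|-r)/K}$ and $\dist(x,\ob)\le K$;
\item[(iii)] no ball of radius $r_0-c\sqrt{\log R}$ is open.
\end{enumerate}
\end{prop}

Property (ii) implies a spectral gap:
\begin{equation}\label{gap}
\text{the second eigenvalue of $A$ is at least }(1+c)\lambda.
\end{equation}
Indeed, for $f$ supported in $A$, paths to nearby obstacles give $\sum_{|x-z|\ge r+K}f(x)^2\lesssim\En(f)$. Let $\eta$ decrease linearly from $1$ to $0$ between radii $r+\sqrt r$ and $r+2\sqrt r$. Then $\En(\eta f)\le(1+o(1))\En(f)$ and $\|\eta f\|^2\ge\|f\|^2-K\En(f)$. Now interpolate and apply the min-max principle in $B(z,r+3\sqrt r)$.

\begin{proof}[Proof of Theorem \ref{main}]
Take $R=\rad$, and let $N$ be the least power of $2$ above $10(\log n)^{C_1}+R^{d+2}$. Let $v_0=\omega_dr_0^d$ correspond to $\lambda_*$. By \eqref{star}, $I(v_0)\le d\log n$, so $v_0\asymp R^d$ by \eqref{surface}.

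Suppose $v(A)\ge v_0+1$ and Proposition \ref{shape}(i),(ii) hold. Then $u^{[N^{-10d}]}$ is supported in $B(z,2r)$, and its Rayleigh quotient is at most $\lambda_*$ by \eqref{trunc}. Hence $e^{-I(v_0+1)}\le2N^dn^{-d}(\log n)^C$. By \eqref{fine}, $I(v_0)\ge d\log n-K$, and then $r_0=\rad+O(1)$ by \eqref{surface}.

Choose $\alpha$ so that $(\log R)^\alpha\gg K$. For $y\in B(0,n)$, let $A_y$ be the torus configuration read from the cube of side $N$ centered at $y$. By a union bound, with probability tending to one every $A_y$ with $v(A_y)\ge v_0$ satisfies the conclusions of Proposition \ref{shape}. By Theorem \ref{B} this includes $A_{y_*}$; let $z_n$ be its center. Since $\mathcal B_n$ is open, (ii) gives $|z_n-x_n|\le\rad^{1-\kappa}+K$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{llt}]
Keep $A=A_{y_*}$. Let $A^\circ=B(y_*,N/3)\setminus\ob$, with principal eigenfunction $\Phi\ge0$ normalized by $\|\Phi\|^2=\beta$. The function $u^{[N^{-10d}]}$ is supported in $A^\circ\subset A$. So \eqref{trunc} and \eqref{gap} give $\|\Phi-u\|_1\le1$. Consequently $\Phi-\phi_+(\cdot-z_n)$ has sup norm $\lesssim1$ and $\ell^1$ norm $\lesssim R^d$. Since $\Phi(y)\ge\Phi(y')/2d$ for open neighbors, $\Phi\ge(2d)^{-N^d}$ on $\mathcal U$.

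The transition matrix killed outside $A^\circ$ has extreme eigenvalues $\pm q$, where $q=1-\lambda(A^\circ)/2d$. The other eigenvalues have modulus at most $q(1-cR^{-2})$. Its $k$-step entries are therefore
\[
q^k\big(2\beta^{-1}\Phi(x)\Phi(y)\1_{\{|x-y|_1+k\text{ even}\}}+O(e^{-ck/R^2})\big).
\]
By Theorem \ref{B}, at a cost $e^{-\rad^c}$ we may condition on $S_{t_0}\in\mathcal U$ and $S_{[t_0,n]}\subset A^\circ$. Suppose $t-t_0$ and $n-t$ exceed $N^{d+2}$. On their parity classes, the laws of $S_n$ and $S_t$ are then proportional to $\Phi$ and $\Phi^2$, up to errors $e^{-N}$. Normalize, and use $r=\rad+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ann}]
Take $R=R_n$, and let $N$ be the least power of $2$ above $10n+R^{d+2}$. We may then run the walk on $\T$. Put $q=1-\lambda/2d$ and $\Gamma(v)=-n\log q$. By translation invariance and the spectral theorem,
\begin{equation}\label{sandwich}
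\P\otimes\Pr(\tau>n)\ge N^{-d}\,\E q^n,\qquad \Pr(\tau>n)\le N^{d/2}q^n.
\end{equation}
For $v\asymp R^d$,
\[
\E\big[q^n;\,v\le v(A)<v+1\big]\le Ce^{-I(v)-\Gamma(v)}\le C\,\E q^n.
\]
The contributions of $v(A)\le cR^d$ and $v(A)\ge CR^d$ are at most $e^{-R^d}\E q^n$. Since $\nu v+\Gamma(v)=H_n(r)+O(R^{d-2})$, the first assertion follows from \eqref{surface}.

The function $\nu v+\Gamma(v)$ has derivative $O(R^{-2})$ at $v_*=\omega_dR^d$, and second derivative $\asymp R^{-d}$. By \eqref{fine}, $(I+\Gamma)(v)\ge(I+\Gamma)(v_*)+(\log R)^2$ when $|v-v_*|\ge KR^{d-1}$. Call $A$ typical if $|r-R|\le K$ and Proposition \ref{shape}(i),(ii) hold. By \eqref{sandwich}, atypical $A$ have annealed probability at most $e^{-c(\log R)^2}$.

Let $A$ be typical and $|x-z|\ge R+K$, with $K$ enlarged so that $u(x)\le N^{-10d}$. Let $P_A$ be the killed transition matrix. By \eqref{gap}, $\|P_A^k\1_x\|\le CN^{-10d}q^k$ for $k\ge n/2$. For every $k\le n$ it follows that
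\[
\Pr(S_k=x,\tau>n)\le N^{d/2}\|P_A^k\1_x\|\,\|P_A^{n-k}\1_x\|\le N^{-9d}q^n.
\]
Summing over $k$ and $x$ and using \eqref{sandwich} gives the outer inclusion.

If $A$ is typical and $|x-z|\le R-6K$, then $A\setminus\{x\}$ is atypical. Otherwise its center would be within $4K$ of $z$ by (ii), and $x$ would be open in it by (i). Closing an unvisited site multiplies the annealed weight by $(1-p)/p$. So the probability that some such $x$ is unvisited is at most $CN^de^{-c(\log R)^2}$.
\end{proof}

\section{Estimates of Surface Order}\label{s:surf}
In this section we prove \eqref{surface}. Fix $v_0\asymp R^d$. The first lemma follows \cite[Lemma 5.5]{DX18}.

\begin{lemma}
Outside an event of probability $e^{-2\nu v_0}$, the inequality $v(A)\ge v_0$ implies
\begin{equation}\label{rough}
r\asymp R,\qquad\|u\|_1\le CR^{d+1},\qquad\|u\|_\infty\le CR.
\end{equation}
\end{lemma}
\begin{proof}
Tile $\T$ by cubes of side $\ell\in[\epsilon R/2,\epsilon R]$. Call a cube sparse if it has fewer than $(1-p)\ell^d/2$ obstacles. For a large $M=M(\epsilon)$, more than $M$ cubes are sparse with probability at most $N^{dM}e^{-cM\ell^d}\le e^{-2\nu v_0}$.

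From any other cube, the walk is killed within $\ell^2+1$ steps with probability at least a constant independent of $\epsilon$. On the other hand, $\sum_xu(x)\Pr^x(\tau\le k)\le k\lambda\|u\|_1$. So for small $\epsilon$ the sparse cubes carry half of $\|u\|_1$. Hence $\|u\|_1\le CR^{d/2}\|u\|$ and $\|u\|_1\le CR^d\|u\|_\infty$. The heat kernel bound at time $k=\lfloor\lambda^{-1}\wedge N^2\rfloor$ gives $\|u\|_\infty\le Ck^{-d/2}\|u\|_1$. Thus $k\le CR^2$, and \eqref{rough} follows.
\end{proof}

\begin{lemma}\label{levels}
Assume \eqref{rough}. Then $|\{u>t\}|\ge v-CtR^{d-1}$ for $1\le t\le cR$, and $|\{t<u\le2t\}|\ge ctR^{d-1}$ for $C\le t\le cR$.
\end{lemma}
\begin{proof}
Since $|\Omega|\le\|u\|_1\ll N$, we can cut $\T$ along slabs avoiding $\Omega$ and work in $\Z^d$. By \eqref{trunc}, at most $CR^{d-1}$ unit cells have both a corner with $u\le t$ and a corner with $u>2t$. So the interpolation of $u^{[2t]}$ is positive on a set of volume at most $|\{u>t\}|+CR^{d-1}$. Its Rayleigh quotient is at most $\lambda(1+Ct/R)$, and \eqref{fk} gives the first bound.

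Let $f=u^{[t]}\wedge t$. The first bound, the isoperimetric inequality and the coarea formula give $\|\nabla f\|_1\ge ctR^{d-1}$. Also $\En(f)\le CtR^{d-1}$. By Cauchy--Schwarz, $f$ varies across at least $ctR^{d-1}$ edges. Those with no endpoint in $\{t<u\le2t\}$ have $|\nabla f|=t$, and there are at most $CR^{d-1}/t$ of them.
\end{proof}

Call $A$ \emph{regular} if \eqref{rough} holds and $\big||\Omega|-v\big|\le CR^{d-1}$.

\begin{lemma}\label{regular}
The estimate \eqref{surface} holds. Given $v(A)\ge v_0$, with probability at least $1-e^{-R^{d-1}}$ the set $A$ is regular and $r\le r_0+C$.
\end{lemma}
\begin{proof}
Opening a ball of radius $r_0+C$ shows that $I(v_0)\le\nu v_0+CR^{d-1}$. For the converse, assume $v\ge v_0$ and \eqref{rough}. We encode an open set containing $\Omega$ with little entropy.

Let $\Sigma_0$ be the union of the components of $\{u>1/2\}$ that meet $\Omega$. If such a component has maximum $M>1$, then $\Delta u\ge-\lambda M$ on it. The maximum principle gives $M\le\frac12+C\lambda M(1+\operatorname{diam})^2$. So every component has $\ell^\infty$-diameter at least $3\ell_*$, for a deterministic dyadic $\ell_*\asymp R$.

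Consider dyadic cubes of side at most $\ell_*$. Call one \emph{active} if it meets $\Sigma_0$, and \emph{mixed} if it is active and contains an obstacle. Let $\Sigma$ be the union of the active cubes that are not mixed. Then $\Omega\subset\Sigma_0\subset\Sigma\subset A$. Put $X=(|\Sigma|-v_0)_+$, and let $n_k$ count the mixed cubes of side $\ell=2^k$. By \eqref{res} and \eqref{trunc}, $n_k\le C(k+1)R^{d-1}$.

For large $k$ we need more. If $Q$ is mixed, the concentric cube $3Q$ contains at least $\ell$ sites of $\Sigma_0$. Either $u\le\sqrt\ell$ at all of them, or $\En_{3Q}(u\wedge\sqrt\ell)\ge c\ell/(k+1)$ by \eqref{res}. Lemma \ref{levels} gives $|\Sigma_0\cap\{u\le\sqrt\ell\}|\le X+C\sqrt\ell R^{d-1}$. Therefore
\[
n_k\le C2^{-k}X+C(k+1)2^{-k/2}R^{d-1}.
\]
Using the first bound for $k<k_0$ and this one for $k\ge k_0$, we get $\sum_kn_k\le C2^{-k_0}X+C(k_0)R^{d-1}$. The number $n_*$ of active cubes of side $\ell_*$ is at most the number of mixed ones plus $|\Sigma|/\ell_*^d$. So $n_*\log N=o(X+R^{d-1})$.

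The set $\Sigma$ is determined by the positions and types of these $n_*$ cubes, together with the types of the children of all mixed cubes. Fix $k_0$ large. The possible $\Sigma$ of cardinality $w$ then number at most $\exp(\frac\nu2(w-v_0)_++CR^{d-1})$. Each is open with probability $e^{-\nu w}$, and $w\ge v_0-CR^{d-1}$ by Lemma \ref{levels}. Summing over $w$ proves \eqref{surface}. Summing over $w\ge v_0+C'R^{d-1}$, with $C'$ large, shows that $|\Omega|\le v_0+C'R^{d-1}$ with the stated conditional probability. Lemma \ref{levels} with $t=1$ completes the proof.
\end{proof}

\section{Obstacle Modifications}\label{s:mod}
\subsection{Stable configurations}
A \emph{move} of complexity $k\ge1$ is a triple $(\sigma,G,G')$. Here $G$ and $G'$ are unions of at most $k$ boxes each, possibly degenerate. The permutation $\sigma$ is the identity, or the cyclic shift of a box by one step in a coordinate direction. The move is allowed for $A$ if $G\subset A$, and it produces $A'=\sigma(A\setminus G)\cup G'$. Call $A$ \emph{stable} if every allowed move satisfies
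\begin{equation}\label{stable}
I(v(A'))\le I(v(A))+\nu(|G'|-|G|)+k(\log R)^\alpha.
\end{equation}
Call $A$ \emph{good} if it is regular and stable.

\begin{lemma}\label{good}
Given $v(A)\ge v_0$, the set $A$ is unstable with probability at most $\exp(-\frac12(\log R)^\alpha)$. For every $v_0\asymp R^d$ there is a good $A$ with $v(A)\ge v_0$ and $I(v(A))\le I(v_0)+1$.
\end{lemma}
\begin{proof}
Fix a move. The set $A'$ does not depend on the sites of $G$, and $A'\subset\sigma A\cup G'$, where $\sigma A$ has the law of $A$. Hence
\[
\P\big(G\subset A,\ I(v(A'))>t\big)\le p^{|G|}\,\P\big(I(v(A\cup G'))>t\big)\le p^{|G|-|G'|}e^{-t}.
\]
Take $t=I(v_0)+\nu(|G'|-|G|)+k(\log R)^\alpha$. Summing over the at most $N^{Ck}$ moves of complexity $k$, and then over $k$, gives the first claim. The second follows because $I(v(A))>I(v_0)+1$ has conditional probability at most $1/e$.
\end{proof}

The second claim turns moves available to all good configurations into bounds on $I$. From now on $A$ is good, and the arguments are deterministic until Section \ref{s:lower}.

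\subsection{The Lipschitz bound and a first approximation by a ball}
\begin{lemma}\label{lip}
There is $K_0\lesssim1$, with $K_0\ge1$, such that $|\nabla u|\le K_0$. With $c_0=1/(10d^2)$, there is $z'$ such that $\|u-\phi_+(\cdot-z')\|_\infty\le R^{1-2c_0}$. Moreover, for $h\ge0$ and $v,v+h\asymp R^d$,
\begin{equation}\label{crude}
h/K-1\le I(v+h)-I(v)\le K(1+h).
\end{equation}
\end{lemma}
\begin{proof}
\emph{Lower bound in \eqref{crude}.} Let $\ell\asymp(\log R)^\alpha$ be dyadic and $t=\ell^d$. By Lemma \ref{levels}, at least $cR^{d-1}$ dyadic cubes of side $\ell$ meet $\{t<u\le2t\}$. If such a cube $Q$ contains an obstacle or a site with $u>3t$, then $\En_Q(u\wedge3t)\ge ct^2/\ell$. By \eqref{trunc} this happens for only $o(R^{d-1})$ cubes. So some open $Q$ has $u\le3t$ on it.

By \eqref{ims}, $J(u\1_{Q^c})\le4d\sum_Qu^2\lesssim1$, so $v(A\setminus Q)\ge v-K$. Stability and Lemma \ref{good} give $I(v_0-K)\le I(v_0)+1-\nu\ell^d+(\log R)^\alpha\le I(v_0)-1$. Now iterate.

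\emph{Lipschitz bound.} For $x\in\ob$, the test function $u+m(x)\1_x/2d$ gives
\begin{equation}\label{open}
v(A\cup\{x\})\ge v+m(x)^2/4d.
\end{equation}
Stability and the lower bound in \eqref{crude} force $m(x)\lesssim1$. Hence $f=\nabla_iu$ satisfies $|f(x)|\lesssim1$ if $x$ or $x+e_i$ is an obstacle, and $Lf(x)=0$ otherwise. Run the walk for $\lceil R^2\rceil$ steps, stopping it at sites of the first kind. This gives $|f|\le K+CR^{-d/2}\|f\|\lesssim1$, because $\|f\|^2\le\lambda\beta\le CR^d$.

\emph{Approximation by a ball.} Let $U$ interpolate $u^{[2]}$. As in Lemma \ref{levels}, $O=\{U>0\}$ has volume at most $v+CR^{d-1}$ and eigenvalue at most $\lambda(1+C/R)$. By \eqref{fk}, $|O\triangle B|\le CR^{d-1/2}$ for some ball $B=B(z',r)$. If $x\notin B$, then $O$ contains the ball of radius $cU(x)/K_0$ around $x$, half of which lies outside $B$. So $U\lesssim R^{1-1/(2d)}$ outside $B$.

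Thus for some $t\lesssim R^{1-1/(2d)}$ the interpolation of $u^{[t]}$ lies in $H_0^1(B)$. By \eqref{trunc} and the spectral gap of $B$, its squared $L^2$ distance to $\phi_+(\cdot-z')$ is at most $C\beta t/R$. The difference is $CK_0$-Lipschitz, so its sup norm is $\lesssim R^{1-1/(2d(d+2))}$.

\emph{Upper bound in \eqref{crude}.} Let $y$ be the obstacle nearest to $z'$, and $\ell=|y-z'|$. Then $r/2\le\ell\le r+C$, and $u\ge cR$ on $B(z',r/3)$. On the annulus $r/4<|x-z'|<\ell$, the function $u$ is superharmonic and $cR^{d+1}(|x-z'|^{-d}-\ell^{-d})$ is subharmonic. Comparing them gives $m(y)\ge c$. By \eqref{open}, stability and Lemma \ref{good}, $I(v_0+c)\le I(v_0)+K$. Again we iterate.
\end{proof}

\subsection{Nondegeneracy and the size of the boundary}
\begin{lemma}\label{nondeg}
We have $\dist(x,\ob)\lesssim1+u(x)$ for all $x$. If $1\le t\le2R^{1-c_0}$ and $u\le t$ outside $B(z,r)$, then $u(x)\le t2^{-i}$ whenever $|x-z|\ge r+K(t+i)$, for $i=0,1,\dots$.
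\end{lemma}
\begin{proof}
Let $\ell=c\dist(x,\ob)$ with $c$ small. We may assume that $\ell$ is large and $u(x)\le\ell$. By Harnack's inequality, $u\le Cu(x)$ on $B(x,2\ell)$. Let $\eta$ be a cutoff that vanishes on a cube $Q\ni x$ of side $\asymp\ell$ and equals $1$ outside $B(x,\ell)$. By \eqref{ims}, $J(\eta u)\le C\ell^{d-2}u(x)^2$. Closing $Q$ and using \eqref{test}, \eqref{stable} and \eqref{crude} gives $\ell^d\lesssim1+\ell^{d-2}u(x)^2$. This proves the first claim.

For the second, it suffices to iterate the following statement: if $0<t\le2R^{1-c_0}$ and $u\le t$ on $B(x,K(1+t))$, then $u(x)\le t/2$. Each site of this ball is at distance $\lesssim1+t$ from an obstacle. By the Lipschitz bound, that obstacle is surrounded by $\gtrsim(1+t)^d$ sites with $u\le t/4$. So there is $k\lesssim(1+t)^2$ such that, with probability at least $0.99$, the walk from $x$ hits $\{u\le t/4\}$ or the edge of the ball by time $k$. Choose $K$ so that it reaches the edge by time $k$ with probability at most $0.01$. The process $(1-\lambda/2d)^{-i}u(S_i)$ is a martingale until $\tau$, and $\lambda k=o(1)$. Optional stopping gives $u(x)\le(1+o(1))(t/4+0.02t)$.
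\end{proof}

In particular, $u\le e^{-\sqrt R}$ outside $B(z',2r)$. Our error terms will be controlled by
\[
\mu(x)=\sum_{|y-x|_1\le4}\min\{u(y)^2,u(y)^{-1}\}.
\]
Write $f^*(x)$ for the maximum of $|f|$ within graph distance $2$ of $x$. The ball of radius $u(x)/K_0$ around $x$ is open in the graph metric, so the difference estimates give $|\nabla^2u|\lesssim1/(1+u)$. Hence
\begin{equation}\label{mu}
\frac{((\nabla u)^*)^2}{1+u}\lesssim\mu,\qquad(\nabla u)^*(\nabla^2u)^*\lesssim\mu,\qquad(u^*)^2\lesssim\mu\ \text{ where }u\lesssim1.
\end{equation}
In particular $\mu\gtrsim1$ at and next to the endpoints of any edge leaving $\Omega$.

\begin{lemma}\label{morrey}
If $Q$ is a cube of side $s\le CR$, then $\mu(Q)\lesssim s^{d-1}$. Consequently $\mu(\T)\lesssim R^{d-1}$.
\end{lemma}
\begin{proof}
Let $Q'$ be a cube of side $s'\lesssim R$. Test the equation with $\eta\,(u\wedge t)$, where $\eta$ is a cutoff for $Q'$ at scale $s'$. The Lipschitz bound gives $\En_{Q'}(u\wedge t)\lesssim t(s')^{d-1}$.

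Paths to the nearest obstacles and Lemma \ref{nondeg} then give $\sum_{Q\cap\{u\le2\}}u^2\lesssim s^{d-1}$. Now let $1\le t\le s$ and $t<u(x)\le2t$. Within distance $Kt$ of $x$ there are $\gtrsim t^d$ sites with $u\ge3t/4$ and $\gtrsim t^d$ sites with $u\le t/4$. By Poincar\'e's inequality, $u\wedge t$ has energy $\gtrsim t^d$ there. Covering $Q$ by cubes of side $Kt$, we get $|Q\cap\{t<u\le2t\}|\lesssim ts^{d-1}$. Sum over dyadic $t$. The sites with $u>s$ contribute at most $Cs^{d-1}$.
\end{proof}

\section{Shifting the Obstacles}\label{s:shift}
\subsection{The effect of one shift}
For a unit lattice vector $e$, write $f_e=f(\cdot-e)$. For a box $Q$, define
\[
F(Q,e)=\langle\1_Q,\,u_em-um_e\rangle,\qquad h(Q,e)=\sum_{x\in\Omega}\big(\1_Q(x+e)-\1_Q(x)\big).
\]
These represent the gain in $v$ and the change in the volume of the clearing when $Q$ is shifted by $e$. Both change sign under $(Q,e)\mapsto(Q-e,-e)$. Let $\partial Q$ be the set of sites of $Q$ with a neighbor outside. Put $\delta(x)=\max\{1,u(x)/4K_0\}$ and
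\[
\cost_s(Q)=s^{d-2}+\frac{\mu(Q)}s+\sum_x\frac{\mu(x)}{\delta(x)}\1\{\dist(x,\partial Q)\le3\delta(x)\le9s\},
\]
with the graph distance.

\begin{lemma}\label{shift}
Let $1\le s\le CR$. Suppose all sides of $Q$ are at most $CR$, and those orthogonal to $e$ are at most $s$. Then $|F(Q,e)|\lesssim\mu(Q)$ and
\[
I\big(v+F(Q,e)\big)\le I(v)+\nu h(Q,e)+K\cost_s(Q).
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{mu}. Let $Q^{\rm in}=\{x\in Q:x-e\notin Q\}$ and $Q^{\rm out}=\{x\in Q:x+e\notin Q\}$. Let $\sigma$ shift $Q$ cyclically by $e$, and put
\[
G=Q^{\rm out}\cap\Omega,\qquad G'=Q^{\rm in}\cap(\Omega+e).
\]
This move is allowed, and $|G'|-|G|=h(Q,e)$. Split $G$ and $G'$ into maximal segments in a direction orthogonal to $e$. Each segment ends at the edge of the face or at a site with $\delta=1$ and $\mu\gtrsim1$. So the complexity is $\lesssim\cost_s(Q)$.

Put $w=u_e-u$ and $f=u+\xi w$, where
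\[
\xi=\big(1-\dist(\cdot,Q)/\delta\big)_+\min\{1,(2-\delta/s)_+\}.
\]
We have $\xi=\1_Q$ wherever $u\le4K_0$, and in particular on $\ob\cup(\ob+e)$. So $f$ vanishes at the obstacles of $A'$, except possibly on $Y=Q^{\rm in}\setminus G'$. Since $Lw=m-m_e$ and $w(m+m_e)=u_em-um_e$, the identities \eqref{ims} give the exact formula
\begin{equation}\label{exact}
J(f)=-F(Q,e)+\sum_{\{x,y\}:x\sim y}w(x)w(y)(\xi(x)-\xi(y))^2.
\end{equation}

The function $\delta$ is $\frac14$-Lipschitz, so $|\xi(x)-\xi(y)|\le C/\delta(x)$ on edges. Every site of $Q$ is within $s/2$ of $\partial Q$. So this difference vanishes unless $\dist(x,\partial Q)\le3\delta(x)\le9s$. By \eqref{mu}, the sum in \eqref{exact} is $\lesssim\cost_s(Q)$.

On $Y$ we have $u_e\le1$, hence $\delta=1$. Setting $f$ to zero on $Y$ therefore increases $J$ by $\lesssim\mu(Y)\le\cost_s(Q)$. The resulting function is supported in $A'$. Its squared norm differs from $\beta$ by at most $CK_0\|u\|_1+\En(u)\lesssim\beta/R$. Also $|F(Q,e)|/R\lesssim\cost_s(Q)\lesssim R^{d-1}$. Thus \eqref{test} gives $v(A')\ge v+F(Q,e)-K\cost_s(Q)$. We conclude by \eqref{stable} and \eqref{crude}.
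\end{proof}

We next express $F$ through the stress tensor. For $U=(b,\mathbf p)\in\R\times\R^d$, let
\[
T(U)=2\,\mathbf p\otimes\mathbf p-(|\mathbf p|^2-\lambda b^2)\Id,
\]
and let $T(U,U')$ be its polarization. Write $[f]=(f,\nabla f)$.

\begin{lemma}\label{stress}
For $e=e_i$ and any $\psi$,
\[
\Big|\langle\psi,u_em-um_e\rangle-\sum_xT([u])e\cdot\nabla\psi\Big|\lesssim\sum_x\big(\mu\,(\nabla\psi)^*+|\nabla u|^2(\nabla^2\psi)^*\big).
\]
\end{lemma}
\begin{proof}
With $w=u_e-u$ we have $u_em-um_e=w(\Delta+\lambda)(u_e+u)$. Put $M_kf=f+\frac12\nabla_kf$. Summation by parts and the product rule give
\[
\langle\psi,u_em-um_e\rangle=\lambda\sum_xu^2\nabla_i\psi-\sum_{k,x}(\nabla_ku)^2\nabla_iM_k\psi-\sum_{k,x}(M_kw)\,\nabla_k(u_e+u)\,\nabla_k\psi.
\]
Replace $M_k\psi$ by $\psi$, $M_kw$ by $-\nabla_iu$, and $\nabla_k(u_e+u)$ by $2\nabla_ku$. The errors are as stated, by \eqref{mu}.
\end{proof}

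\subsection{Increments of the tail}
\begin{proof}[Proof of \eqref{fine}]
Fix $v_0\asymp R^d$ and an integer $1\le s\le cR$, and take $A$ from Lemma \ref{good}. Put the origin at a site nearest to $z'$, and let $b=\lceil4r\rceil$. For each $i$, consider the pairs $(Q,e_i)$ for which the $i$-th side of $Q$ is $[b',b]$ with $|b'|\le b$, and the cross-section is a cube of side $s$ meeting $[-b,b]^{d-1}$. There are at most $CR^d$ pairs. Their front faces miss $\Omega$, so $0\le h\le s^{d-1}$. Summing over all pairs,
\[
\sum h=ds^{d-1}|\Omega|=s^{d-1}\big(dv+O(R^{d-1})\big).
\]

For fixed $i$, we have $\sum\1_Q=s^{d-1}(x_i+b+1)$ on $[-b,b]^d$, and $u$ is negligible outside $B(z',2r)$. Moreover $\sum_x\operatorname{tr}T([u])=2\lambda\beta=dv$. Lemmas \ref{stress} and \ref{morrey} therefore give $|\sum(F-h)|\lesssim s^{d-1}R^{d-1}$.

A site of $B(z',2r)$ with $\delta\le3s$ is within $3\delta$ of $\partial Q$ for at most $C\delta s^{d-2}R$ boxes. Every site lies in at most $Cs^{d-1}R$ boxes. So $\sum\cost_s\lesssim s^{d-2}R^d\lesssim\sum|h|/s$. The same estimates hold for the reversed pairs $(Q-e_i,-e_i)$, for which $-s^{d-1}\le h\le0$.

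Given $K_1\lesssim1$, we can thus find $K_2\lesssim1$ such that each of the two families contains a pair with
\[
F-h\ge K_1\cost_s-K_2|h|/s.
\]
For this pair, Lemma \ref{shift} gives $I(v_0+F)\le I(v_0)+1+\nu h+K\cost_s$. By \eqref{crude},
\[
I(v_0+F)\ge I(v_0+h)+(K_1/K)\cost_s-K(1+K_2|h|/s).
\]
Here $K$ does not depend on $K_1$, and $\cost_s\ge1$. Taking $K_1$ large, we obtain
\begin{equation}\label{step}
I(v_0+h)\le I(v_0)+\nu h+K|h|/s-1.
\end{equation}
In particular $h\ne0$. So for either sign, \eqref{step} holds for some integer $h$ of that sign with $|h|\le s^{d-1}$.

To pass from $v$ to $v+H$, apply \eqref{step} repeatedly. When the remaining distance is $H'\ge1$, use $s=\lfloor\min\{(H')^{1/(d-1)},cR\}\rfloor$. When $H'<1$, finish with \eqref{crude}. The total error is
\[
\lesssim1+\int_0^{|H|}\big((x\vee1)^{-1/(d-1)}+R^{-1}\big)\,dx\lesssim1+|H|^{\frac{d-2}{d-1}}+|H|/R.
\]
This bounds $I(v+H)-I(v)-\nu H$ from above. Exchanging $v$ and $v+H$ bounds it from below.
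\end{proof}

\subsection{The first variation}
\begin{lemma}\label{ward}
Let $X$ be a smooth vector field supported in a cube of side $s\in[1,R]$, with $|D^kX|\le s^{-k}$ for $0\le k\le d$. Then
\[
\Big|\sum_x\big(T([\bu])-\1_\Omega\Id\big):DX\Big|\lesssim s^{d-2}.
\]
\end{lemma}
\begin{proof}
If all sides of $Q$ are at most $Cs$, then $|F(Q,e)|\lesssim s^{d-1}$. Apply Lemma \ref{shift} and \eqref{fine} to $(Q,e)$ and to $(Q-e,-e)$. This gives
\begin{equation}\label{balance}
|F(Q,e)-h(Q,e)|\lesssim\cost_{Cs}(Q)+\cost_{Cs}(Q-e).
\end{equation}
Let $\psi=X_i$ and $e=e_i$. If the site $y'$ lies beyond the support of $\psi$ in every coordinate, then
\[
\psi=\sum_y(\nabla_1^-\cdots\nabla_d^-\psi)(y)\,\1_{[y,y']},
\]
where $\nabla^-$ denotes backward differences. The coefficients are $O(s^{-d})$, and are supported in a cube of side $Cs$. Average over $y'$ in a cube of side $s$, placed so that all the boxes have sides between $s$ and $Cs$.

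A given site $x$ is within $3\delta(x)$ of the boundary for at most a fraction $C\delta(x)/s$ of these boxes. By Lemma \ref{morrey}, the average cost is $\lesssim s^{d-2}$. Since $F$ and $h$ are linear in $\1_Q$, \eqref{balance} yields
\[
\Big|\langle\psi,u_em-um_e\rangle-\sum_\Omega\nabla_i\psi\Big|\lesssim s^{d-2}.
\]
Apply Lemma \ref{stress} and sum over $i$. Replacing $\nabla X$ by $DX$ costs $\lesssim s^{d-2}$. So does replacing $u$ by $\bu$, because $|T([u])-T([\bu])|\lesssim\mu+1/R$.
\end{proof}

\subsection{Proof of Proposition \ref{shape}(iii)}\label{s:lower}
Let $\ell=\epsilon\sqrt{\log R}$ and $k=\lfloor\sqrt R\rfloor$. For $y\in\T$, let $\mathcal A_y$ be the event that $A$ is regular, $r_0\le r\le r_0+C$, and $B=B(y,r_0-\ell)$ is open. On this event $|B|\ge|\Omega|-C\ell R^{d-1}$. By Lemma \ref{levels}, $B$ then contains at least $R^{d-1}$ sites with $u\le C'\ell$.

For any set $G$ of $k$ such sites, the test function $u\1_{G^c}$ gives $v(A\setminus G)\ge v_0-Ck\ell^2$. The map $(A,G)\mapsto A\setminus G$ is injective, since $G$ is the set of obstacles of the image in $B$. There are at least $(R^{d-1}/k)^k\ge R^{k/2}$ choices of $G$. By \eqref{fine},
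\[
\P(\mathcal A_y)\,R^{k/2}\Big(\frac{1-p}p\Big)^k\le e^{-I(v_0-Ck\ell^2)}\le e^{-I(v_0)+2\nu Ck\ell^2}.
\]
For small $\epsilon$ this gives $\P(\mathcal A_y)\le e^{-I(v_0)}R^{-k/4}$. A union bound over $y$ proves (iii) with $c=\epsilon/2$, the smaller constant allowing for centers off the lattice.\qed

\section{Ball Clearing}\label{s:clear}
It remains to prove Proposition \ref{shape}(i),(ii) for good $A$. Let $z$ be the barycenter of $\bu$. We take $z$ as the origin and write $B=B(0,r)$. Let $W\ge1$ be minimal such that
\[
\|\bu-\phi_+\|_\infty\le W,\qquad\Omega\triangle B\subset\{x:\big||x|-r\big|\le W\}.
\]
By Lemma \ref{nondeg},
\begin{equation}\label{W}
\|\bu-\phi_+\|_\infty\le t\ \text{ and }\ 1\le t\le R^{1-c_0}\quad\Longrightarrow\quad W\lesssim t.
\end{equation}
Lemmas \ref{lip} and \ref{nondeg} give $|z-z'|\lesssim R^{1-2c_0}$, and hence $W\le R^{1-c_0}$. Put
\[
\gamma=c_0/(20d),\qquad s=W^{1+\gamma},\qquad\ell=W^{1+2\gamma}.
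\]
Assuming that $W$ exceeds a large power of $\log R$, we will show that
\begin{equation}\label{goal}
\|\bu-\phi_+\|_\infty\lesssim W^{1-\gamma}.
\end{equation}
By \eqref{W} this forces $W\lesssim1$, and then (i) and (ii) follow from Lemma \ref{nondeg}. Since $R\ge W^{1+c_0}$, we have
\begin{equation}\label{scales}
\ell^2/R\le W^{1-2\gamma},\qquad\ell^{d-1}+\ell^{d+2}/R^2\le2W^{d-c_0}.
\end{equation}

\subsection{Local comparison}
Fix $x_0$ on the sphere $\partial B$. Let $\nn$ be the inner normal there, and from now on put $h(x)=(x-x_0)\cdot\nn$. In $B(x_0,C\ell)$ we have $|\phi-h|\le W^{1-\gamma}$, and so
\begin{equation}\label{flat}
(h-3W)_+\le\bu\le(h+3W)_+.
\end{equation}

\begin{lemma}\label{compare}
Let $\mathcal C\subset B(x_0,C\ell)$ be convex, and let $b$ satisfy $|Db-\nn|\le1/(4d)$ near $\mathcal C$. In each case below, assume that $\psi$ vanishes within distance $2$ of the complement of $\mathcal C$, and extend it by zero.

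(a) If $\psi=(\bu-b_+)_+$ on $\mathcal C$, and $Z=\mathcal C\cap\Omega\cap\{b\le0\}$, then
\[
\sum_{\mathcal C\cap\{b>0\}}|\nabla\psi|^2+\sum_Z\big(|\nabla\bu-\nabla b|^2+1-|\nabla b|^2\big)-2\langle\psi,\Delta b\rangle\lesssim W^{d-c_0}.
\]

(b) If $\psi=(b-\bu)_+$ on $\mathcal C$, and $Z=(\mathcal C\cap\{b>0\})\setminus\Omega$, then
\[
\sum_Z\big(|\nabla b|^2-1\big)+2\langle\psi,\Delta b\rangle\lesssim W^{d-c_0}.
\]
\end{lemma}
\begin{proof}
Put $f=\bu-\psi$ in case (a), and $f=\bu+\psi$ in case (b). Let $Q\supset\mathcal C$ be a cube of side $C\ell$. Call a site of $Q$ exceptional if it is adjacent to the boundary of $Q$, $\mathcal C$, $\Omega$ or $\mathcal C\cap\{b>0\}$. By Lemma \ref{morrey} and the assumption on $Db$, there are $\lesssim\ell^{d-1}$ exceptional sites. So the move with $\sigma$ the identity, $G=Q\cap\Omega$ and $G'=Q\cap\{f>0\}$ has complexity $\lesssim\ell^{d-1}$.

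Use the test function $\tilde f$ equal to $f$ on $Q$ and to $u$ elsewhere. Since $\En_Q(\bu)\le\En_Q(u)$ and $u,f\le C\ell$ on $Q$,
\[
J(\tilde f)\le\En(f)-\En(\bu)+K(\ell^{d-1}+\ell^{d+2}/R^2),\qquad\big|\|\tilde f\|^2-\beta\big|\le C\ell^{d+2}.
\]
Also $|\En(f)-\En(\bu)|\lesssim\ell^d$. Now \eqref{test}, \eqref{stable}, \eqref{fine} and \eqref{scales} give
\begin{equation}\label{almost}
\En(\bu)-\En(f)+|G|-|G'|\lesssim W^{d-c_0}.
\end{equation}
We use below that $\En(g_+,g_-)\le0$ for every $g$.

In case (a), $|G|-|G'|=|Z|$ and $f=b_+-(b_+-\bu)_+$ on $\mathcal C$. Therefore
\[
\En(\bu)-\En(f)=\En(\psi)+2\En(f,\psi)\ge\En(\psi)+2\En(b,\psi)+2\En(b_-,\psi).
\]
At nonexceptional sites, $\nabla b_-\cdot\nabla\psi=-\1_Z\nabla b\cdot\nabla\bu$, and $\nabla\psi=\nabla\bu$ on $Z$. Substitute in \eqref{almost} and complete the square.

In case (b), $|G'|-|G|=|Z|$ and $f=b+(\bu-b)_+$ on $\mathcal C$. Therefore $\En(\bu)-\En(f)=\En(\psi)-2\En(f,\psi)\ge\En(\psi)-2\En(b,\psi)$. Finally, $\nabla\psi=\nabla b$ at the nonexceptional sites of $Z$.
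\end{proof}

Let $g=\nabla\bu-\1_\Omega D\phi$. We claim that
\begin{equation}\label{cacc}
\sum_{B(x_0,2s)}|g|^2\lesssim W^2s^{d-2}.
\end{equation}
Apply (a) with $\mathcal C=B(x_0,5s)$ and $b=h+4W(1-2\eta)$. Here $\eta$ is a smooth cutoff equal to $1$ on $B(x_0,3s)$ and supported in $B(x_0,4s)$. By \eqref{flat}, the function $\psi$ vanishes near $\partial\mathcal C$, is at most $7W$, and equals $\bu-b_+$ on $B(x_0,3s)$. Moreover $|\Delta b|\le CW/s^2$, $\big|1-|\nabla b|^2\big|\le CW/s$, and $|Z|\le CWs^{d-1}$. So the sum of $|\nabla\bu-\nn|^2$ over $\Omega\cap B(x_0,2s)$ is $\lesssim W^2s^{d-2}$. Since $|D\phi-\nn|\le W/s$ there, and $|g|^2\lesssim\mu$ off $\Omega$, we obtain \eqref{cacc}.

\subsection{Linearization}
Put $w=\bu-\phi$. At depth $k=r-|x|\ge s/4$, we have $|w|\le W$ and $|L(u-\phi)|\le CR^{-3}$. The difference estimates give
\begin{equation}\label{interior}
|\nabla w|+|g|\le CW/k.
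\end{equation}

\begin{lemma}\label{linear}
If the site $y$ has depth $t=r-|y|\ge s/2$, then $|w(y)|\lesssim W^{1-\gamma}$.
\end{lemma}
\begin{proof}
\emph{The test field.} Let $\theta$ be a smooth probability density at scale $W$, supported in $B(y,W)$. After rescaling, Lemma \ref{green} gives $\zeta_0$ and $\mathbf c\in\R^d$ with $|\mathbf c|\le CR^{-d-1}$ and
\[
\mathcal L\zeta_0=\theta-\mathbf c\cdot x\ \text{ in }B,\qquad\partial_{|x|}\zeta_0+\tfrac{d-1}r\zeta_0=0\ \text{ on }\partial B,\qquad|D^k\zeta_0|\lesssim(W+|x-y|)^{2-d-k}.
\]
Put $\dd(x)=t+|x-y|$. Let $\chi$ be a cutoff with $|D^k\chi|\le C\dd^{-k}$. We take it to be $0$ on $B(0,r/4)\cup B(y,t/8)$ and $1$ outside $B(0,r/2)\cup B(y,t/4)$. Extend $\zeta=\chi\zeta_0$ across $\partial B$ by a higher order radial reflection, and cut it off outside $B(0,(1+c)r)$. Define $X=\zeta D\phi/|D\phi|^2$. Then
\[
|D^k\zeta|+|D^kX|\lesssim\dd^{2-d-k},\qquad k\le d+3.
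\]
On $\partial B$ we have $\phi''=-\frac{d-1}r\phi'$, so the boundary condition says that $\nn\cdot(DX)\nn=0$ there.

All sums below are over $B(0,2r)$. We have $\sum\dd^{-d}\lesssim1$ and $\sum\dd^{1-d}\lesssim R$, and $\sum\mu\dd^{1-d}\lesssim1$ by Lemma \ref{morrey}. Over any spherical shell of thickness one, $\sum\dd^{1-d}\lesssim1$ and $\sum\dd^{-d}\lesssim1/s$.

\emph{Expansion of the first variation.} Split $X$ along dyadic annuli around $y$. The piece at scale $\dd$ has amplitude $\lesssim\dd^{2-d}$, so Lemma \ref{ward} gives
\begin{equation}\label{ward2}
\Big|\sum\big(T([\bu])-\1_\Omega\Id\big):DX\Big|\lesssim1.
\end{equation}
With $V=(\phi,D\phi)$ and $\Theta=(T(V)+\Id):DX$, the summand equals
\begin{equation}\label{expand}
T([\bu]-\1_\Omega V):DX+2T([\bu],\1_\Omega V):DX-\1_\Omega\Theta.
\end{equation}

The first term is $\lesssim(|g|^2+W^2/R^2)\dd^{1-d}$. Cover the layer $\big||x|-r\big|\le s$ by balls as in \eqref{cacc}, on each of which $\dd$ varies by a bounded factor. Deeper inside, use \eqref{interior} on each shell. The sum of the first term is then $\lesssim W^2/s$ in absolute value.

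In the second term we may drop $\1_\Omega$, at a cost $\lesssim\sum\mu\dd^{1-d}$. Put $Y=(DX+DX^{\mathsf T}-\operatorname{div}X\,\Id)D\phi$. Then
\[
T([\bu],V):DX=\nabla\bu\cdot Y+\lambda\bu\phi\operatorname{div}X,\qquad-\operatorname{div}Y+\lambda\phi\operatorname{div}X=\mathcal L\zeta,
\]
where the second identity follows from $\mathcal L\phi=0$ and $\zeta=X\cdot D\phi$. Sum by parts. Since $\bu\le C\dd$, the discretization error is $\lesssim\sum\bu|D^2Y|\lesssim1$. So the second term contributes $2\sum\bu\mathcal L\zeta+O(K)$.

The same calculation in the continuum gives $\int_BT(V):DX=\int_B\phi\mathcal L\zeta$. Also $\int_B(T(V)-\Id):DX=0$, because this tensor is divergence free and annihilates $\nn$ on $\partial B$. Hence $2\int_B\phi\mathcal L\zeta=\int_B\Theta$. For the corresponding lattice sums this holds up to $O(K)$. Subtracting it from \eqref{ward2}, we get
\[
\Big|2\sum(\bu-\phi_+)\mathcal L\zeta-\sum(\1_\Omega-\1_B)\Theta\Big|\lesssim1+W^2/s.
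\]
On $\partial B$ we have $\Theta=2\nn\cdot(DX)\nn=0$. So $|\Theta|\lesssim W\dd^{-d}$ on $\Omega\triangle B$, and the second sum is $\lesssim W^2/s$ in absolute value. The same bound holds for the part of the first sum outside $B$. Thus
\begin{equation}\label{weak}
\Big|\sum_Bw\,\mathcal L\zeta\Big|\lesssim1+W^2/s.
\end{equation}

\emph{Evaluation at $y$.} The function $\zeta_1=(1-\chi)\zeta_0$ is supported well inside $\Omega$, where $|Lw|\le CR^{-2}$. Therefore
\[
\Big|\sum w\,\mathcal L\zeta_1\Big|\le\sum|Lw|\,|\zeta_1|+W\sum|(\mathcal L-L)\zeta_1|\lesssim1.
\]
So \eqref{weak} holds with $\mathcal L\zeta_0=\theta-\mathbf c\cdot x$ in place of $\mathcal L\zeta$. Since the origin is the barycenter of $\bu$, we have $|\sum_Bw\,x|\le C(W^2R^d+R^{d+1})$. The term $\mathbf c\cdot x$ thus contributes at most $C(1+W^2/R)$. By \eqref{interior}, $|\sum w\theta-w(y)|\le C(1+W^2/t)$. As $W^2/s=W^{1-\gamma}$, the lemma follows.
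\end{proof}

\subsection{Proof of \eqref{goal}}
By Lemma \ref{linear} and the definition of $W$, we need only consider a site $x_1$ with $\big||x_1|-r\big|\le s/2$. Let $x_0$ be the nearest point of $\partial B$, and let $x'$ be the component of $x-x_0$ orthogonal to $\nn$. Put $\mathcal C=\{|x'|\le\ell,\ |h|\le s\}$. By Lemma \ref{linear}, there is $W'\lesssim W^{1-\gamma}$ such that $|\bu-h|\le W'$ near the face $\{h=s\}$. Define
\[
q=W'+\frac{8W}{\ell^2}\Big(|x'|^2+d(s^2-h^2)+(2d+1)s(s-h)\Big).
\]
In $\mathcal C$ we have $q\ge W'$, and $q\ge4W$ near the lateral boundary. Furthermore
\[
\Delta q=-16W/\ell^2,\qquad\nn\cdot Dq\le-8Ws/\ell^2,\qquad|Dq|\le CW/\ell.
\]
Since $s\gg W$, it follows that $|\nabla(h+q)|\le1\le|\nabla(h-q)|$.

Apply Lemma \ref{compare}(a) with $b=h+q$, and (b) with $b=h-q$. In both cases $\psi$ vanishes near $\partial\mathcal C$, by \eqref{flat} and the choice of $W'$. All terms on the left side are nonnegative, so $W\ell^{-2}\|\psi\|_1\lesssim W^{d-c_0}$. Since $|\nabla\psi|\lesssim1$,
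\[
\|\psi\|_\infty^{d+1}\lesssim\|\psi\|_1\lesssim W^{d+1+4\gamma-c_0}\le W^{(d+1)(1-\gamma)}.
\]
At $x_1$ we have $x'=0$, so $q(x_1)\le W'+CWs^2/\ell^2\lesssim W^{1-\gamma}$. Hence $|\bu(x_1)-h(x_1)_+|\lesssim W^{1-\gamma}$. This proves \eqref{goal}. Together with Lemmas \ref{regular} and \ref{good} and Section \ref{s:lower}, it completes the proof of Proposition \ref{shape}.\qed

\appendix
\section{The linearized boundary problem}
Here $r=1$ and $\lambda=j^2$, and $B$ is the unit ball.

\begin{lemma}\label{green}
Let $\theta$ be a smooth probability density supported in $B(y,\sigma)\subset B$, with $|D^k\theta|\le C_k\sigma^{-d-k}$. There are $\mathbf c\in\R^d$ with $|\mathbf c|\le C$ and $\zeta\in C^\infty(\overline B)$ such that $\mathcal L\zeta=\theta-\mathbf c\cdot x$ in $B$, $\partial_{|x|}\zeta+(d-1)\zeta=0$ on $\partial B$, and
\[
|D^k\zeta(x)|\le C_k'\log(2/\sigma)\,(\sigma+|x-y|)^{2-d-k},\qquad k\ge0.
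\]
\end{lemma}
\begin{proof}
With this boundary condition $\mathcal L$ is self-adjoint with compact resolvent. We find its kernel by separating variables. In degree $0$, the only regular solution is $\phi$, which violates the boundary condition. In degree $1$, the functions $\partial_i\phi$ satisfy it. Their radial part $\phi'$ has no zero in $(0,1]$, so they are ground states in that degree. In higher degrees the bottom of the spectrum is strictly larger. So the kernel is spanned by the $\partial_i\phi$.

Since $\int_Bx_k\partial_i\phi=-\delta_{ik}\int_B\phi$, there is a bounded $\mathbf c$ making $f=\theta-\mathbf c\cdot x$ orthogonal to the kernel. Put
\[
\zeta=\int_0^1e^{-t\mathcal L}f\,dt+e^{-\mathcal L/2}\mathcal L^{-1}e^{-\mathcal L/2}f.
\]
For $t\le1$, the kernel of $e^{-t\mathcal L}$ is at most $e^{j^2}$ times the Neumann heat kernel. The latter is at most $Ct^{-d/2}e^{-c|x-x'|^2/t}$ \cite[Section 3.2]{Dav89}. So the second term is bounded, and integrating in $t$ gives the estimate for $k=0$. Interior and boundary Schauder estimates \cite[Chapter 6]{GT01}, applied at scale $\sigma+|x-y|$, give the others.
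\end{proof}

\end{document}
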